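\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ram}{Ram}

\title{The gonality of curves on the square of a modular curve and the monodromy of pairs of elliptic curves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

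The Frey--Mazur conjecture, which goes back to \cite{Mazur}, predicts that over a number field the $N$-torsion of an elliptic curve determines its isogeny class once $N$ is large, perhaps in terms of the degree of the field alone. For the function field $K$ of a curve $B$, the part of the degree is played by the \emph{gonality} of $B$, the least degree of a finite map $B\to\PP^1$.

\begin{question}
Let $E_1,E_2$ be non-isotrivial, geometrically non-isogenous elliptic curves over $K$. Does the gonality of $B$ bound the integers $N$ such that $E_1[N]\simeq E_2[N]$? More generally, how large can the index of the monodromy group of $E_1\times E_2$ be, compared with the gonality?
\end{question}

For a single elliptic curve, the corresponding problem is to estimate the gonality of modular curves. Abramovich \cite{Abr} proved that in characteristic zero it grows linearly with the index, and Poonen \cite{Poonen} proved that it tends to infinity in each characteristic $p$.

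For a pair, one has to bound from below the gonality of \emph{every} curve on a surface: $X(N)\times X(N)$, or one of its quotients such as those of Kani and Schanz \cite{KS}. Bakker and Tsimerman \cite{BT} answered the first question positively in characteristic zero, for prime $N$; see \cite{CS} for consequences for the monodromy of products. Their proof rests on volume estimates in the hyperbolic metric and, as they point out, does not apply in characteristic $p$. The closest later work that we know is Sajadi's Frey--Mazur theorem for semistable elliptic curves over function fields \cite{Saj}.

In this article we treat characteristic $p$, using the supersingular points in place of the hyperbolic metric. Our geometric result applies to any curve with as many rational points as the modular and Shimura curves of Ihara \cite{Ihara}.

\begin{mainthm}[See Proposition \ref{main}]\label{A}
Let $q=r^2$ be a power of the prime $p$, with $r$ an integer. There is a constant $c(q)>0$ with the following property. Let $X/\F_q$ be a smooth projective geometrically connected curve of genus $g\ge2$ with $|X(\F_q)|\ge(r-1)(g-1)$, and let $k\supset\F_q$ be algebraically closed. Let $C$ be the normalization of an integral curve in $(X\times X)_k$ whose projections are finite and separable, of degrees $d_1,d_2$. Then
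\[\gon(C)\ \ge\ c(q)\,g\,\min(d_1+d_2,\ g).\]
\end{mainthm}

This gives a linear bound, of the same shape as Abramovich's, for the monodromy of a pair of elliptic curves.

\begin{mainthm}[See Corollary \ref{index}]\label{B}
For every prime $p$ there is a constant $c_p$ with the following property. Let $K$ be the function field of a curve of gonality $\gamma$ over an algebraically closed field of characteristic $p$, and let $E_1,E_2$ be elliptic curves over $K$ with $j(E_1),j(E_2)\notin K^p$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] the image of the absolute Galois group of $K$ in $\prod_{\ell\ne p}\SL_2(\Z_\ell)^2$, acting on the Tate modules of $E_1$ and $E_2$, has index at most $c_p\gamma$;
\item[(b)] $P(j(E_1),j(E_2))=0$ for some non-zero $P\in\F_{p^{12}}[U,V]$ of degree at most $c_p\gamma$.
\end{itemize}
\end{mainthm}

For each $\gamma$, case (b) concerns only finitely many plane curves. By counting points, we can control congruences on these curves too. This answers the first question in every positive characteristic, with no hypothesis on the reduction of the $E_i$.

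\begin{mainthm}[See Proposition \ref{geomisog} and Corollary \ref{ratisog}]\label{C}
For every prime $p$ there is a constant $c'_p$ with the following property. Let $B$ be a smooth projective geometrically connected curve over a field $k$ of characteristic $p$, let $K=k(B)$, and let $\gamma$ be the gonality of $B_{\bar k}$. Let $E_1,E_2$ be elliptic curves over $K$, not both isotrivial, such that $E_1[N]\simeq E_2[N]$ for some $N>c'_p\gamma$ prime to $p$. Then $E_1$ and $E_2$ are isogenous over $\overline K$. If $N$ is prime, they are isogenous over $K$.
\end{mainthm}

\noindent\textbf{Remarks:}
\begin{itemize}
\item[--] Theorem \ref{C} contains the Frey--Mazur conjecture for non-isotrivial curves over global function fields, in a form uniform in the degree: the bound $c'_pn$ works for all extensions of degree $n$ of $\F_p(t)$, whatever their genus.
\item[--] Theorem \ref{A} is optimal up to the constant. The curve $X_k$ has a separable function $\phi$ of degree at most $g+1$, so $\gon(C)\le(g+1)d_1$. For $p\nmid m$, the components of the curves $\phi(y)=\phi(x)^m$ have unbounded degree and gonality at most $(g+1)^2$.
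\item[--] The bound in Theorem \ref{B}(a) is also optimal up to the constant, as one sees by taking for $E_1$ the universal curve over $X(N)$ and for $E_2$ a general curve. The hypothesis on the $j$-invariants is harmless, because every non-isotrivial elliptic curve is an iterated Frobenius twist of one that satisfies it.
\item[--] Outside case (b), a congruence modulo $N$ forces $N^3\le 2c_p\gamma$. We do not prove such a cubic bound for the non-isogenous pairs in case (b), and the exponent in Theorem \ref{C} is probably not the best one. Our constants are effective but depend on $p$, and we claim nothing in characteristic zero.
\end{itemize}

To prove Theorem \ref{A}, we take a function of small degree on $C$ and evaluate sections of a line bundle on jets at the points of a general fibre and at their translates by the two partial Frobenius maps. Auxiliary functions of this kind come from the work of Stepanov and Bombieri \cite{Bom} and of St\"ohr and Voloch \cite{SV}. The orders of the jets are modelled on the weights in the Drinfeld--Vl\u{a}du\c{t} bound \cite{DV}, which we view on $X\times X$ as Hallouin and Perret do \cite{HP}. The rational points of $X$ make the degree of the bundle of jets small, while the ramification of the function makes the cokernel of the evaluation map large.

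Section \ref{s1} shows that correspondences of small degree on $X$ are rigid and defined over a small field. Theorem \ref{A} is proved in Section \ref{s2}. In Section \ref{s3}, we apply it to a twist of $X(N)$ and prove Theorems \ref{B} and \ref{C}.

\medskip\noindent\textbf{Notation.}
\begin{itemize}
\item Unless otherwise stated, $k$ is an algebraically closed field of characteristic $p$.
\item We often use that $\gon(C')\le\gon(C)$ if $C$ dominates $C'$; see \cite[Proposition A.1]{Poonen}.
\item If $X$ is a curve over $\F_q$, then $F$ is the $k$-linear $q$-Frobenius endomorphism of $X_k$, and $S=(X\times X)_k$.
\item For a divisor $D$ on $S$, we put $e_1(D)=D\cdot(\mathrm{pt}\times X)$, $e_2(D)=D\cdot(X\times\mathrm{pt})$ and $e(D)=e_1(D)+e_2(D)$. The Hodge index theorem gives the Castelnuovo--Severi inequality $D^2\le2e_1(D)e_2(D)$, and one has $K_S\cdot D=(2g-2)e(D)$.
\end{itemize}

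\section{Curves with many points}\label{s1}

In Sections \ref{s1} and \ref{s2}, $q=r^2$ and $X$ are as in Theorem \ref{A}. We put $\kappa=\frac{r-1}{2(q+1)}<1$.

\subsection{Functions and divisors of small degree}

We begin with a variant of Ogg's classical point-counting argument (cf. \cite{Poonen}).

\begin{lem}\label{gonX}
One has $\gon(X_k)\ge\kappa g$.
\end{lem}

\begin{proof}
Let $\phi\in k(X)$ be non-constant. After composing with an automorphism of $\PP^1_k$, we may assume that $\phi$ has no pole in $X(\F_q)$. The function $\phi\circ F-\phi$ is non-zero, since its two terms have different degrees. It has degree at most $(q+1)\deg\phi$ and vanishes on $X(\F_q)$. Hence $(q+1)\deg\phi\ge(r-1)(g-1)\ge(r-1)g/2$.
\end{proof}

\begin{lem}\label{rigid}
Let $\Omega\supset k$ be algebraically closed, and let $D\subset S_\Omega$ be an integral curve dominating both factors, with $2e_1(D)<\kappa g$. Then $D$ is defined over $k$.
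\end{lem}

\begin{proof}
Spread $D$ out to a flat family of integral curves dominating both factors, over an integral $k$-variety. It is enough to show that any two closed fibres $D',D''$ are equal.

For $\xi\in X(k)$, let $D'(\xi)$ and $D''(\xi)$ be their restrictions to $\{\xi\}\times X$. The divisor $D'-D''$ is algebraically trivial and $\operatorname{Pic}^0(S)=\operatorname{Pic}^0(X_k)^2$, so the class of $D'(\xi)-D''(\xi)$ does not depend on $\xi$. Fix $\xi_0$. Then $D'(\xi)+D''(\xi_0)$ and $D''(\xi)+D'(\xi_0)$ are linearly equivalent effective divisors of degree $2e_1(D)$, so they are equal by Lemma \ref{gonX}. For all but finitely many $\xi$, both $D'(\xi)$ and $D''(\xi)$ are disjoint from $D'(\xi_0)+D''(\xi_0)$, whence $D'(\xi)=D''(\xi)$. Thus $D'=D''$.
\end{proof}

\subsection{Fields of definition of correspondences}

\begin{defi}
A \emph{separable correspondence} is an integral curve $\Gamma\subset S$ whose two projections are finite and separable. We denote its normalization by $C$, the projections by $x,y:C\to X_k$, and their degrees by $d_1,d_2$. We put $d=d_1+d_2$.
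\end{defi}

The Riemann--Hurwitz formula, applied to both projections, and the adjunction formula give
\begin{equation}\label{genus}
(g-1)d\ \le\ 2g(C)-2\ \le\ \Gamma^2+(2g-2)d\ \le\ d^2+2gd.
\end{equation}

\begin{prop}\label{field}
Let $\delta=(256r^6)^{-1}$. A separable correspondence with $d<\delta g$ is defined over $\F_{q^6}$.
\end{prop}

\begin{proof}
Suppose that $\Gamma$ is not defined over $\F_{q^6}$. For $0\le a,b\le3$, let $\Gamma_{ab}=(F^a\times F^b)^*\Gamma$. This effective divisor has irreducible support, with $e_1(\Gamma_{ab})=q^bd_1$ and $e_2(\Gamma_{ab})=q^ad_2$. If two of these divisors had the same support, then comparing the ratios $e_2/e_1$ would show that their indices differ by $(s,s)$ with $1\le s\le3$. Then $\Gamma$ would be stable under $(F\times F)^s$, hence defined over $\F_{q^s}\subset\F_{q^6}$. So the sixteen supports are distinct.

For $\xi\in X(\F_q)$, the map $F^s\times1$ is the identity on $\{\xi\}\times X$. Hence $\Gamma\cap\Gamma_{s0}$ contains the scheme $\Gamma\cap(\{\xi\}\times X)$, which has length $d_1$. For $1\le s\le3$, we obtain
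\[\Gamma\cdot\Gamma_{s0}\ge|X(\F_q)|\,d_1,\qquad\text{and likewise}\qquad\Gamma\cdot\Gamma_{0s}\ge|X(\F_q)|\,d_2.\]
By \eqref{genus}, we also have $\Gamma^2\ge-(g-1)d$.

Put $W=\sum_{a,b}r^{-a-b}\Gamma_{ab}$. The operators $r^{-1}(F\times1)^*$ and $r^{-1}(1\times F)^*$ preserve intersection numbers. We expand $W^2$ and discard the non-negative terms whose indices differ in both coordinates. This gives
\[W^2\ \ge\ 16\,\Gamma^2+8\sum_{s=1}^3(4-s)r^{-s}|X(\F_q)|\,d\ \ge\ (g-1)d,\]
because $(r-1)\sum_{s=1}^3(4-s)r^{-s}=3-r^{-1}-r^{-2}-r^{-3}\ge17/8$. On the other hand, $e_i(W)\le16r^3d_i$, so $W^2\le512r^6d_1d_2\le128r^6d^2$. Therefore $d\ge\delta g$.
\end{proof}

\section{The gonality of a correspondence}\label{s2}

Let $\Gamma$ be a separable correspondence, and let $f:C\to\PP^1$ have degree $n=\gon(C)$. By minimality, $f$ is separable. Let $\widetilde C\to\PP^1$ be its Galois closure, and let $\sigma_1,\dots,\sigma_n:\widetilde C\to C$ be the distinct $\PP^1$-morphisms; they have a common degree $\nu$. Let $\Omega$ be an algebraic closure of $k(\widetilde C)$. For $1\le i\le n$ and $a,b\ge0$, put
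\[z_{iab}=(F^ax\sigma_i,\ F^by\sigma_i)\in S(\Omega).\]
These points are distinct. Indeed, the degrees of the two coordinates, as morphisms $\widetilde C\to X_k$, determine $a$ and $b$; moreover $F$ is injective on points and $C\to\Gamma$ is birational.

\subsection{Separation of jets}

\begin{prop}\label{jets}
Let $M\ge1$ and $\varepsilon>0$. There is $c=c(q,M,\varepsilon)>0$ such that, if $n\le cg\min(d,g)$, then $X_k$ has a line bundle $\mathcal M$ with $0<\deg\mathcal M\le2\varepsilon g$ and the following property. For all large $m$, the bundle $\mathcal L=(\mathcal M\boxtimes\mathcal M)^{\otimes m}$ has a surjective restriction map
\[H^0(S_\Omega,\mathcal L)\longrightarrow\bigoplus_{z\in\Sigma}\mathcal L_z/\mathfrak m_z^m\mathcal L_z,\qquad\text{where }\Sigma=\{z_{iab}:1\le i\le n,\ 0\le a,b<M\}.\]
\end{prop}

\begin{proof}
Put $c_1=2M^2c/\kappa$, and choose $c$ so that $c_1+M\sqrt c+\sqrt{2c_1}\le\varepsilon$. Let $D\subset S_\Omega$ be an integral curve. Write $e=e(D)$ and $s=|D\cap\Sigma|$, and let $m_z$ be the multiplicity of $D$ at $z$.

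\emph{Step 1: one has $s\le c_1ge$.} We may assume $s>0$.

Suppose first that $D$ is a fibre, say $D=\{F^ax\sigma_i\}\times X$, so that $e=1$. The points of $\Sigma$ on $D$ are the $z_{jab}$ with $x\sigma_j=x\sigma_i$. The number of such $j$ is $[k(C):K_1]$, where $K_1$ is generated by $f$ and $x^*k(X)$. The curve with function field $K_1$ dominates $X_k$, so $[K_1:k(f)]\ge\kappa g$ by Lemma \ref{gonX}. Thus $s\le Mn/(\kappa g)\le c_1g$.

Suppose next that $2e\ge\kappa g$. Then $s\le M^2n\le M^2cg^2\le c_1ge$.

In the remaining case, $D$ is defined over $k$ by Lemma \ref{rigid}. Since it contains some $z_{iab}$, it is the image of $\Gamma$ under the bijective map $F^a\times F^b$. Counting the points in general fibres gives $e\ge d$, and so $s\le M^2cgd\le c_1ge$.

\emph{Step 2: one has $\sum_{z\in\Sigma}m_z\le\varepsilon ge$.} The geometric genus of $D$ is positive, so
\[\sum_zm_z(m_z-1)\ \le\ 2p_a(D)-2\ =\ D^2+(2g-2)e\ \le\ e^2+2ge.\]
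By the Cauchy--Schwarz inequality, $\sum_zm_z\le s+e\sqrt s+\sqrt{2sge}$. We bound the middle term using $s\le M^2cg^2$, and the other two using Step 1.

\emph{Step 3: conclusion.} Blow up $\Sigma$ in $S_\Omega$. Let $E$ be the exceptional divisor and $L$ the pull-back of $\mathrm{pt}\times X+X\times\mathrm{pt}$. By Step 2, the class $\varepsilon gL-E$ is nef. Step 2 applied to a fibre through a point of $\Sigma$ also shows that $\varepsilon g\ge1$, so there is an integer $\lambda$ with $\varepsilon g<\lambda\le2\varepsilon g$. For small $t>0$, the decomposition
\[\lambda L-E=(1-t)(\varepsilon gL-E)+\big((\lambda-(1-t)\varepsilon g)L-tE\big)\]
is the sum of a nef class and an ample class. Hence $\lambda L-E$ is ample. By Serre's vanishing theorem, any $\mathcal M$ of degree $\lambda$ has the required property.
\end{proof}

\subsection{Jets along the graphs of Frobenius}

Let $A$ be a power of $r$. Put $w_a=\min(1,2-a/A)$ for $0\le a<2A$, and $w_a=0$ for all other $a\in\Z$. Define
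\[\Phi=\sum_aw_a^2-(r-1)\sum_{a<b}r^{a-b}w_aw_b,\qquad\qquad\Theta=\sum_{0\le a,b\le A}r^{-\max(a,b)}.\]

\begin{lem}\label{weights}
One can choose $A$ and $\varepsilon>0$, depending only on $r$, so that
\[0<\frac r{r-1}\left(\Phi+8\varepsilon r^{2A}\right)<\frac\Theta2.\]
\end{lem}

\begin{proof}
Expanding the squares shows that
\[\Phi=\frac{r-1}2\sum_{a<b}r^{a-b}(w_a-w_b)^2,\]
where $a,b$ run over $\Z$. The pairs with $a<0\le b$ contribute at most $\frac r{2(r-1)}$. Every other non-zero term has $0\le a<2A$ and $|w_a-w_b|\le(b-a)/A$, so these terms contribute at most $\frac{r-1}A\sum_{j\ge1}j^2r^{-j}$. As $A\to\infty$, we therefore have
\[\limsup\frac r{r-1}\Phi\le\frac{r^2}{2(r-1)^2},\qquad\text{while}\qquad\frac\Theta2\longrightarrow\frac12\sum_{j\ge0}(2j+1)r^{-j}=\frac{r(r+1)}{2(r-1)^2}.\]
It suffices to take $A$ large and then $\varepsilon$ small.
\end{proof}

We fix such $A$ and $\varepsilon$. Let $T$ be a power of $r$ divisible by $Ar^{2A}$, and put $t_a=Tw_ar^{-a}$ for $0\le a<2A$. The $t_a$ are positive integers, and \emph{$t_a$ is a power of $p$ for $a\le A$}. Their sum $\rho$ is at most $Tr/(r-1)$.

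\begin{defi}
Let $\Pi_a=\{(F^a\xi,\xi):\xi\in X\}\subset S$ and $\Pi=\sum_at_a\Pi_a$. For a line bundle $\mathcal N$ on $X_k$, let
\[\mathcal J(\mathcal N)=\mathrm{pr}_{2*}\big(\mathrm{pr}_1^*\mathcal N|_\Pi\big).\]
This is a vector bundle of rank $\rho$ on $X_k$, with an evaluation map $H^0(\mathcal N)\otimes\OO_X\to\mathcal J(\mathcal N)$.
\end{defi}

\begin{lem}\label{degree}
If $\deg\mathcal N\le4\varepsilon gT$, then $\deg\mathcal J(\mathcal N)\le(g-1)T^2(\Phi+8\varepsilon r^{2A})$.
\end{lem}

\begin{proof}
The bundle $\mathcal J(\mathcal N)$ has a filtration whose graded pieces are the restrictions to $\Pi_b$ of $\mathrm{pr}_1^*\mathcal N\big(-j\Pi_b-\sum_{a<b}t_a\Pi_a\big)$, for $0\le b<2A$ and $0\le j<t_b$. Since $\Pi_b^2=-q^b(2g-2)$, it follows that
\[\deg\mathcal J(\mathcal N)=\deg\mathcal N\sum_bt_bq^b+(g-1)\sum_bt_b(t_b-1)q^b-\sum_{a<b}t_at_b\,\Pi_a\cdot\Pi_b.\]
The first term is at most $4\varepsilon gT^2r^{2A}\le8\varepsilon(g-1)T^2r^{2A}$, and the second is at most $(g-1)T^2\sum w_b^2$.

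Let $a<b$, and let $u$ be a uniformizer defined over $\F_q$ at a point of $X(\F_q)$. Above this point, $\Pi_a\cap\Pi_b$ is cut out by $u^{q^a}-u^{q^b}$. Hence $\Pi_a\cdot\Pi_b\ge q^a(r-1)(g-1)$. We conclude by noting that $t_at_bq^a=T^2w_aw_br^{a-b}$.
\end{proof}

\subsection{A local estimate}

Let $R=k[[\pi]]$, and let $\tau_1,\dots,\tau_n\in R$ be distinct. For a power $m$ of $p$, let $\Lambda_m\subset R^n$ be the $R$-subalgebra generated by $(\tau_1^m,\dots,\tau_n^m)$. By the Vandermonde formula,
\begin{equation}\label{vdm}
\operatorname{length}(R^n/\Lambda_m)=m\sum_{i<j}\ord(\tau_i-\tau_j).
\end{equation}
If $t$ is another power of $p$, the $t$-th power of any element of $\Lambda_m$ lies in $\Lambda_{mt}$.

\begin{lem}\label{local}
For $0\le a<2A$, let $\xi_a=(\xi_{ia})_i$ and $\eta_a=(\eta_{ia})_i$ be elements of $\Lambda_{q^a}$. Put $P_i=\prod_a(U-\xi_{ia})^{t_a}$ and $Q_i=\prod_b(V-\eta_{ib})^{t_b}$. Then the cokernel of
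\[R[U,V]\longrightarrow\bigoplus_{i=1}^nR[U,V]/(P_i,Q_i)\]
has length at least $T^3\Theta\sum_{i<j}\ord(\tau_i-\tau_j)$.
\end{lem}

\begin{proof}
We first separate the points with different indices $(a,b)$. Replace $\xi_{ia},\eta_{ia}$ by $\xi_{ia}+c_a,\ \eta_{ia}+c_a$, where $(c_a)\in k^{2A}$; this preserves the hypothesis. Each summand of the target has the basis $U^\alpha V^\beta$ with $0\le\alpha,\beta<\rho$. In these bases, the entries of the matrix of our map are polynomials in the $c_a$ with coefficients in $R$. The length of the cokernel is the least valuation of a maximal minor, so the desired inequality is a Zariski-closed condition on $(c_a)$. It is therefore enough to prove it for general $(c_a)$. Thus we may assume that $\xi_{ia}-\xi_{ia'}$ and $\eta_{ia}-\eta_{ia'}$ are units whenever $a\ne a'$.

By the Chinese remainder theorem, the cokernel then surjects onto the direct sum, over $0\le a,b\le A$, of the cokernels of the maps
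\[\psi_{ab}:R[U,V]\longrightarrow\bigoplus_iR[U,V]\big/\big(U^{t_a}-\xi_{ia}^{t_a},\ V^{t_b}-\eta_{ib}^{t_b}\big).\]
Here we have used that $t_a$ and $t_b$ are powers of $p$. The ring $R[U,V]$ is free of rank $t_at_b$ over $R[U^{t_a},V^{t_b}]$. So $\psi_{ab}$ is a direct sum of $t_at_b$ copies of the homomorphism
\[R[U^{t_a},V^{t_b}]\longrightarrow R^n,\qquad U^{t_a}\mapsto\xi_a^{t_a},\quad V^{t_b}\mapsto\eta_b^{t_b}.\]
Since $t_aq^a=Tr^a$ and $t_bq^b=Tr^b$, the image of this homomorphism lies in $\Lambda_m$ with $m=Tr^{\min(a,b)}$. We conclude by \eqref{vdm}, as $t_at_bm=T^3r^{-\max(a,b)}$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{main}
Let $c=c(q,2A,\varepsilon)$ be the constant of Proposition \ref{jets}. For every separable correspondence, one has $\gon(C)>cg\min(d,g)$.
\end{prop}

\begin{proof}
Suppose that $n\le cg\min(d,g)$. Let $\mathcal M$ be given by Proposition \ref{jets}, and take $T$ so large that its conclusion holds for $m=2T$. Put $\mathcal N=\mathcal M^{\otimes2T}$ and $\mathcal J=\mathcal J(\mathcal N)$. On $\widetilde C$, consider the evaluation map
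\[\mathrm{ev}:H^0(S,\mathcal N\boxtimes\mathcal N)\otimes\OO_{\widetilde C}\longrightarrow\mathcal V:=\bigoplus_{i=1}^n(x\sigma_i)^*\mathcal J\otimes(y\sigma_i)^*\mathcal J.\]
The geometric generic fibre of $\mathcal V$ is the space of sections of $\mathcal N\boxtimes\mathcal N$ on a finite scheme supported on $\Sigma$. In local coordinates $u,u'$ on the two factors, the ideal of this scheme at $z_{iab}$ is $(u^{t_a},u'^{\,t_b})$, which contains $\mathfrak m^{2T}$. So $\mathrm{ev}$ is generically surjective. Its image is globally generated, hence of non-negative degree, and therefore
\begin{equation}\label{upper}
\operatorname{length}(\operatorname{coker}\mathrm{ev})\ \le\ \deg\mathcal V\ =\ n\nu\rho d\,\deg\mathcal J.
\end{equation}

We now bound the length from below at a point $v\in\widetilde C(k)$, with completed local ring $R$. Choose $\tau\in k(C)$ that is regular, \'etale and injective on the finite set $\{\sigma_i(v)\}$, and put $\tau_i=\tau\sigma_i\in R$. For $i\ne j$, the integer $\ord(\tau_i-\tau_j)$ is the order of contact of $\sigma_i$ and $\sigma_j$ at $v$. By the usual formula for the different, $\sum_{j\ne i}\ord(\tau_i-\tau_j)$ is the multiplicity at $v$ of $\sigma_i^*\Ram(f)$, where $\Ram(f)$ is the ramification divisor. This includes the case of wild ramification.

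Any $h\in k(C)$ regular at all the $\sigma_i(v)$ can be approximated there, to any order, by polynomials in $\tau$. Submodules of finite $R$-modules are closed, so $(h\sigma_i)_i\in\Lambda_1$.

Next, choose $u\in k(X)$ that is regular, \'etale and injective on the finite set formed by all the $F^ax\sigma_i(v)$ and $F^ay\sigma_i(v)$, and trivialize $\mathcal N$ near this set. Put
\[\xi_{ia}=uF^ax\sigma_i\in R,\qquad\eta_{ia}=uF^ay\sigma_i\in R.\]
The function $uF^a$ is a $q^a$-th power in $k(X)$, so $\xi_a,\eta_a\in\Lambda_{q^a}$. The coordinate $u$ identifies $\mathcal V\otimes R$ with $\bigoplus_iR[U,V]/(P_i,Q_i)$. Approximating sections of $\mathcal N$ by polynomials in $u$ shows that the image of $\mathrm{ev}$ lies in the image of $R[U,V]$. Thus Lemma \ref{local} applies. Summing over $v$, we find
\begin{equation}\label{lower}
\operatorname{length}(\operatorname{coker}\mathrm{ev})\ \ge\ \tfrac12T^3\Theta\,n\nu\deg\Ram(f).
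\end{equation}

By \eqref{genus}, one has $\deg\Ram(f)=2g(C)-2+2n>(g-1)d$. We compare \eqref{upper} with \eqref{lower}, using Lemma \ref{degree} and $\rho\le Tr/(r-1)$. After division by $n\nu d(g-1)T^3$, this gives
\[\frac\Theta2\le\frac r{r-1}\left(\Phi+8\varepsilon r^{2A}\right),\]
which contradicts Lemma \ref{weights}.
\end{proof}

\begin{cor}
Only finitely many separable correspondences on $X$ have gonality at most $c\delta g^2$.
\end{cor}

\begin{proof}
They have $d<\delta g$ by Proposition \ref{main}, so they are defined over $\F_{q^6}$ by Proposition \ref{field}. There are finitely many curves of bounded degree on a projective surface over a finite field.
\end{proof}

\section{Application to pairs of elliptic curves}\label{s3}

From now on $r=p$ and $q=p^2$. The constants implied by $\ll$ and $\gg$ depend only on $p$, and $N\ge7$ is an integer prime to $p$.

\subsection{A twist of $X(N)$}

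We recall the model of $X(N)$ on which the supersingular points are rational (cf. \cite{Ihara} and \cite[\S3]{BGGP}). Let $\mathcal G$ be the \'etale $\F_q$-group scheme with geometric points $(\Z/N\Z)^2$, on which Frobenius acts by $-p$. Since $(-p)^2=q$, it has a perfect alternating pairing into $\mu_N$. By \cite[Theorems 1--3]{Stu}, the pairs $(E,\iota)$, where $\iota:\mathcal G\to E[N]$ is an isomorphism respecting the pairings, have a fine moduli space. It has a smooth, geometrically connected compactification $X/\F_q$, which is a twist of $X(N)$.

The group $G=\SL_2(\Z/N\Z)/\{\pm1\}$ acts on $X$ over $\F_q$ by $(E,\iota)\cdot h=(E,\iota h)$, with quotient map $j:X\to\PP^1$. The genus satisfies $g-1=|G|(N-6)/(12N)$. In particular,
\[|G|/84\le g\le|G|,\qquad 2|G|\ge N^3/2.\]

\begin{lem}
One has $|X(\F_q)|\ge(p-1)(g-1)$.
\end{lem}

\begin{proof}
Every supersingular elliptic curve has a model over $\F_q$ with Frobenius endomorphism $-p$, so every supersingular point of $X$ is rational. By the mass formula \cite[Corollary 12.4.6]{KM}, there are $(p-1)|G|/12$ such points.
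\end{proof}

\subsection{The monodromy of a pair}\label{setup}

Let $B/k$ be a curve of gonality $\gamma$ with function field $K$. Let $E_1,E_2$ be elliptic curves over $K$ whose invariants $j_1,j_2$ are not in $K^p$. Choose level structures $\iota_1,\iota_2$ over a separable closure of $K$, respecting the pairings. The Galois action on them defines a subgroup $H\subset\SL_2(\Z/N\Z)^2$ and a connected $H$-cover $\widetilde B\to B$, with an equivariant map $\widetilde B\to S$. The image $\Gamma$ of this map is a separable correspondence.

Let $\overline H$ be the image of $H$ in $G\times G$; it acts faithfully on the normalization $C$ of $\Gamma$, and $|H|\le4|\overline H|$. The functions $j_1,j_2$ descend to separable functions on $B_0=C/\overline H$, where the sum of their degrees is
\[\Delta=d\,|G|/|\overline H|.\]

\begin{prop}\label{dichotomy}
Either $[\SL_2(\Z/N\Z)^2:H]\ll\gamma$, or the following hold: $d<\delta g$, the curve $\Gamma$ is defined over $\F_{p^{12}}$, and $\Delta\ll\gamma$.
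\end{prop}

\begin{proof}
Since $\widetilde B$ dominates $C$, Proposition \ref{main} gives
\[g\min(d,g)\ll\gon(\widetilde B)\le|H|\gamma.\]
If $d\ge\delta g$, this implies $|G|^2\ll|H|\gamma$, which is the first alternative. If $d<\delta g$, it implies $d|G|\ll|\overline H|\gamma$, and Proposition \ref{field} gives the field of definition.
\end{proof}

\begin{cor}\label{index}
Theorem \ref{B} holds.
\end{cor}

\begin{proof}
If the first alternative of Proposition \ref{dichotomy} holds for every $N$, we obtain (a). Suppose that the second holds for some $N$. The plane curve parametrized by $(j_1,j_2)$ is the image of $\Gamma$ under $j\times j$, so it is defined over $\F_{p^{12}}$. Its degree is at most $\Delta$, which gives (b).
\end{proof}

\subsection{Congruences}

In the second case of Proposition \ref{dichotomy}, we use the standard Rankin--Selberg argument for distinguishing two local systems by their traces over a small field.

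\begin{prop}\label{geomisog}
In the situation of Section \ref{setup}, suppose that $E_1[N]\simeq E_2[N]$ and that $E_1,E_2$ are not isogenous over $\overline K$. Then $N\ll\gamma$.
\end{prop}

\begin{proof}
The two components of each $(h_1,h_2)\in H$ are conjugate by a fixed element of $\mathrm{GL}_2(\Z/N\Z)$. Hence $\tr h_1=\tr h_2$, and $H$ has index at least $2|G|\ge N^3/2$. We may therefore assume that the second alternative of Proposition \ref{dichotomy} holds, and also that $N>4p^6$. We regard $C$ and $B_0$ as curves over $\F_{p^{12}}$.

Let $\mathcal E$ be a fixed elliptic curve with invariant $j$ over $\PP^1_{\F_p}\setminus\{0,1728,\infty\}$, and fix a prime $\ell\ne p$. Let $\mathcal W$ be the sheaf of trace-zero endomorphisms of the rational $\ell$-adic Tate module of $\mathcal E$. It is lisse of rank $3$, self-dual and pure of weight $0$. At an $\F_Q$-point where $\mathcal E$ has Frobenius trace $a$, its trace is $a^2/Q-1$.

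Let $B_0^\circ\subset B_0$ be the open set where $j_1,j_2\notin\{0,1728,\infty\}$. On it, put $\mathcal E_i=j_i^*\mathcal E$ and $\mathcal W_i=j_i^*\mathcal W$. By Igusa's theorem \cite{Igusa}, the geometric monodromy group of $\mathcal E_i$ is open in $\SL_2(\Z_\ell)$, so it acts absolutely irreducibly on $\mathcal W_i$.

\emph{Step 1: $\mathcal W_1$ and $\mathcal W_2$ are not geometrically isomorphic.} Otherwise their geometric homomorphisms form a line. Frobenius acts on this line by a cube root of unity, because both determinants are trivial. So the $\mathcal W_i$ become isomorphic over a finite extension of $\F_{p^{12}}(B_0)$. Since $\mathrm{PGL}_2\simeq\mathrm{SO}_3$, the Tate modules of $\mathcal E_1,\mathcal E_2$, with coefficients in $\overline\Q_\ell$, then differ by a character. Its square is trivial, as the determinants agree.

Over a finitely generated field of characteristic $p$, abelian varieties with isomorphic rational Tate modules are isogenous (Zarhin and Mori, see \cite[Chapter XII]{MB}). Thus $j_1,j_2$ satisfy a modular equation, contrary to our hypothesis.

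\emph{Step 2: if $Q$ is a power of $p^{12}$ and $4\sqrt Q<N$, then $\mathcal W_1$ and $\mathcal W_2$ have the same trace at every $z\in B_0^\circ(\F_Q)$.} Write $Q=q^m$, and lift $z$ to a geometric point of $C$. The $Q$-Frobenius moves this lift by some $(h_1,h_2)\in H$. Its $i$-th projection to $X$ is a pair $(\mathcal E_{i,z},\iota)$. If $\varphi_i$ is the Frobenius endomorphism of $\mathcal E_{i,z}$ over $\F_Q$, then $F^m$ sends this pair to $(\mathcal E_{i,z},\varphi_i\iota(-p)^{-m})$. The only automorphisms of $\mathcal E_{i,z}$ are $\pm1$, so
\[\varphi_i\iota=\pm(-p)^m\iota h_i.\]
Hence the Frobenius traces $a_1,a_2$ satisfy $a_1\equiv\pm a_2\pmod N$. As $|a_i|\le2\sqrt Q<N/2$, we have $a_1^2=a_2^2$.

\emph{Step 3: for $i=1,2$, the geometric cohomology group $H^1_c(B_0^\circ,\mathcal W_1\otimes\mathcal W_i)$ has dimension $\ll\Delta$.} The complement of $B_0^\circ$ has at most $3\Delta$ geometric points. By \eqref{genus} and $d<g\le|G|$,
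\[2g(B_0)-2\le(2g(C)-2)/|\overline H|\le3gd/|\overline H|\le3\Delta.\]
Let $\beta$ be the largest ramification break of $\mathcal W$; it depends only on $p$. Separable pull-back with ramification index $e$ gives breaks at most $e\beta$, because the Herbrand function satisfies $\psi(t)\le et$. The breaks of a tensor product are at most the largest break of its factors. So the Swan conductors of $\mathcal W_1\otimes\mathcal W_i$ add up to at most $27\beta\Delta$. The claim follows from the Grothendieck--Ogg--Shafarevich formula (see \cite[Chapters 1--2]{Katz}), since $H^0_c=0$ and $\dim H^2_c\le1$.

\emph{Step 4: conclusion.} Choose a power $Q$ of $p^{12}$ with $N/(4p^6)\le\sqrt Q<N/4$. By Step 2, the sums of the traces of $\mathcal W_1\otimes\mathcal W_1$ and of $\mathcal W_1\otimes\mathcal W_2$ over $B_0^\circ(\F_Q)$ are equal. The group $H^2_c$ is $\Q_\ell(-1)$ for the first sheaf and, by Step 1, zero for the second. By Deligne's theorem \cite{Del}, the eigenvalues of Frobenius on $H^1_c$ have absolute value at most $\sqrt Q$. The trace formula and Step 3 now give $Q\ll\Delta\sqrt Q$. Thus $N\ll\Delta\ll\gamma$.
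\end{proof}

\begin{cor}\label{ratisog}
Theorem \ref{C} holds.
\end{cor}

\begin{proof}
Here $k$ is any field of characteristic $p$. We first work over $K'=\bar k(B)$.

Let $E/K'$ be non-isotrivial with $j(E)\in K'^{\,p}$. Then $E$ is the Frobenius twist of an elliptic curve over $K'$, namely a suitable quadratic twist of any curve with invariant $j(E)^{1/p}$. This descent changes neither the isogeny class nor the $N$-torsion. So we may assume that each non-isotrivial $E_i$ has $j(E_i)\notin K'^{\,p}$.

Say that $E_1$ is non-isotrivial, and let $H_1$ be the Galois group of $K'(E_1[N])/K'$. The curve with function field $K'(E_1[N])$ dominates $X_{\bar k}$. By Lemma \ref{gonX}, we get $|H_1|\ge\kappa g/\gamma\gg N^3/\gamma$. For $c'_p$ large enough, it follows that
\begin{equation}\label{big}
|H_1|>2N(N+1)>24.
\end{equation}
An isotrivial elliptic curve has geometric monodromy of order at most $24$, so $E_2$ is non-isotrivial as well. For $c'_p$ large enough, Proposition \ref{geomisog} then shows that $E_1$ and $E_2$ are isogenous over $\overline K$.

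Suppose finally that $N$ is prime, and return to the original curves over $K$. The absolute Galois group of $K$ acts on $\operatorname{Hom}_{\overline K}(E_1,E_2)\simeq\Z$ by a character $\chi$ with values in $\{\pm1\}$. Every $\sigma$ in this group satisfies
\[\tr(\sigma\mid E_1[N])=\tr(\sigma\mid E_2[N])=\chi(\sigma)\tr(\sigma\mid E_1[N]).\]
If $\chi$ were non-trivial, the Galois image on $E_1[N]$ would contain a coset, consisting of matrices of trace zero, of a subgroup of index at most $2$ in $H_1$. But at most $N(N+1)$ matrices over $\F_N$ have trace zero and a given determinant. This contradicts \eqref{big}. So $\chi$ is trivial, and the isogeny is defined over $K$.
\end{proof}

\end{document}
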